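\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}

\title[Quadruples and quintuples of sums of two squares]
{The $k$-tuple conjecture for sums of two squares: quadruples and quintuples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Freiberg, Kurlberg and Rosenzweig conjectured that a finite pattern of shifts occurs infinitely often among the sums of two squares unless a congruence forbids it. For three shifts this is a theorem of Hooley from 1973, which answered a question of Littlewood. We prove the conjecture for every pattern of four shifts, and for every pattern of five shifts that are congruent modulo $4$. The proof for four shifts is elementary. For five, we construct rational solutions whose denominators involve four primes supplied by the Green--Tao theorem, and we clear the denominators using the Vieta involutions of a cubic surface of Markoff type.
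\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

If multiplicities are ignored, the energy levels of a free particle on the square torus $\RR^2/2\pi\ZZ^2$ form the set
\[
 \SS:=\{a^2+b^2: a,b\in\ZZ\}.
\]
The Berry--Tabor conjecture \cite{BT} leads one to expect that, on the scale of their mean spacing, these levels resemble a Poisson process. Following Connors and Keating \cite{CK}, Freiberg, Kurlberg and Rosenzweig \cite{FKR} derived this behavior from a conjecture of Hardy--Littlewood type, which predicts how often a fixed pattern of shifts appears in $\SS$. This paper concerns the most basic consequence of their conjecture, namely that the pattern appears infinitely often.

Let $\bh$ be a set of $k$ integers. For a prime $p\not\equiv1\bmod4$, let $\delta_{\bh}(p)$ be the limit, as $\beta\to\infty$, of the proportion of residues $n\bmod p^\beta$ for which every element of $n+\bh$ is a sum of two squares modulo $p^\beta$. The limit exists, and the singular series
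\[
 \mathfrak S_{\bh}:=\prod_{p\not\equiv1\bmod4}\frac{\delta_{\bh}(p)}{\delta_{\{0\}}(p)^{k}}
\]
is positive precisely when every $\delta_{\bh}(p)$ is positive \cite[Section 5]{FKR}. In that case the prediction is that
\begin{equation}\label{eq:HL}
 \#\{1\le n\le x: n+\bh\subseteq\SS\}\sim \mathfrak S_{\bh}\,x\Big(\frac{N(x)}{x}\Big)^k\qquad(x\to\infty),
\end{equation}
where $N(x)\asymp x/\sqrt{\log x}$ counts the elements of $\SS$ up to $x$. Its qualitative form is as follows.

\begin{conjecture}[{\cite[Conjecture 2.1]{FKR}}]\label{con:main}
If $\mathfrak S_{\bh}>0$, then $n+\bh\subseteq\SS$ for infinitely many integers $n$.
\end{conjecture}

The case $k=3$ is a problem of Littlewood, solved by Hooley \cite{Hoo73} in 1973. Every case $k\ge4$ is recorded as open in \cite{FKR}. We settle the case $k=4$, and we settle the case $k=5$ for shifts in a single class modulo $4$. To state the result, put
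\[
 S_2:=\{0\}\cup\{2^\beta m:\beta\ge0,\ m\in\ZZ,\ m\equiv1\bmod4\},
\]
and note that $\SS\subseteq S_2$.

\begin{theorem}\label{thm:main}
\textup{(a)} Conjecture \ref{con:main} holds for $k=4$. More precisely, let $\bh$ be a set of four integers, and suppose that $n_0+\bh\subseteq S_2$ for some integer $n_0$, as is the case whenever $\mathfrak S_{\bh}>0$. Then, for all large $x$,
\[
 \#\{1\le n\le x:n+\bh\subseteq\SS\}\gg_{\bh}\log x.
\]

\textup{(b)} Let $\bh$ be a set of five integers, all congruent to one another modulo $4$. Then $n+\bh\subseteq\SS$ for infinitely many integers $n$.
\end{theorem}

The hypothesis in (a) is plainly necessary. Thus the prime $2$ alone decides whether a given configuration of four levels occurs, and every configuration that occurs does so infinitely often. Part (b) gives a complete answer for arithmetic progressions of length five.

\begin{corollary}\label{cor:AP}
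Let $d\ge1$. The set $\SS$ contains infinitely many five-term arithmetic progressions with common difference $d$ if and only if $4\mid d$.
\end{corollary}

Our results fall well short of the full conjecture. They say nothing about $k\ge6$ or about the remaining quintuples, and the solutions we construct are far sparser than \eqref{eq:HL} predicts.

The main ingredient in (b) is the following statement about integer points on a surface.

\begin{proposition}\label{prop:key}
Let $g_1,\dots,g_5$ be distinct integers. Suppose that $g_1<g_2<g_3$, that $g_1\equiv g_2\bmod2$, and that two of $g_1,g_2,g_3$ are congruent modulo $3$. Then there exist a product $\tau$ of four distinct primes congruent to $1$ modulo $4$, and an integer $\alpha$, with the following properties. Put $\alpha_j:=\alpha+8\tau g_j$ and $E:=2\tau(g_5-g_4)$.
\begin{itemize}
\item[(i)] The numbers $\alpha_1,\alpha_2,\alpha_3$ are odd squares.
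\item[(ii)] The equation
\begin{equation}\label{eq:surface}
 t^2+\alpha_4=(bc+E-1)^2+(b+c)^2
\end{equation}
has integer solutions $(b,c,t)$ with $t$ odd, $\tau\mid t^2+\alpha$, and $|t|$ arbitrarily large.
\end{itemize}
\end{proposition}

\section{Discussion}\label{sec:discussion}

For $k=2$, Hooley \cite{Hoo74} and Indlekofer \cite{Ind} obtained lower bounds of the order predicted by \eqref{eq:HL}. Walsh \cite{Wal} has recently proved asymptotics for shifted convolutions of divisor functions, and he indicates that his method should adapt to the case $k=2$ of \eqref{eq:HL}. For $k=3$, Hooley's theorem \cite{Hoo73} rests on the theory of ternary quadratic forms; see also Cochrane and Dressler \cite{CD} for the pattern $\{0,1,2\}$.

For $k\ge4$ we know of two kinds of earlier results. The first treats particular patterns by explicit constructions. For example, Choudhry and Maji \cite{CM} deal with $\{0,1,2,4\}$, $\{0,1,2,4,5\}$ and $\{0,4,8,12,16\}$. The second kind comes from sieve methods. McGrath \cite{McG} showed that an infinite set of multiples of $4$, admissible in the sense of prime tuples, contains an infinite subsequence each of whose initial segments has infinitely many translates in $\SS$. This produces patterns of every length, but it does not identify them.

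\subsection{The method}
Suppose that $h-\gamma$ and $h'-\gamma$ are both squares. Then $n=t^2-\gamma$ makes $n+h$ and $n+h'$ sums of two squares for every $t$. Given four shifts, we split them into two pairs and solve $t^2-\gamma=t'^2-\gamma'$ by factoring. A suitable splitting exists except in one $2$-adic class, for which we use a second identity. This gives one solution. We then pass a Pell conic through it, and the classical theory of binary quadratic equations gives infinitely many.

Given five shifts, we first accommodate three of them on a single quadratic polynomial $n=(t^2+\alpha)/(2\tau)$. This requires three squares whose differences are in prescribed ratios, and these have a classical parametrization. The price is the denominator $\tau$, a product of four binary linear forms. For $n$ to be an integer we need $-1$ to be a square modulo $\tau$, and we arrange for the four forms to take prime values congruent to $1$ modulo $4$. The use of the theory of linear equations in primes in Diophantine problems of this kind goes back to Browning, Matthiesen and Skorobogatov \cite{BMS} and to Harpaz, Skorobogatov and Wittenberg \cite{HSW}, who were concerned with rational points.

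The remaining two shifts are accommodated by \eqref{eq:surface}, which a change of variable turns into a cubic surface of Markoff type. It has an obvious integer point, but at that point $\tau$ need not divide $t^2+\alpha$. We move the point by Vieta involutions, first along one conic and then along another, until the divisibility holds at all four primes at once. The idea of using Weil's bound to pass from a conic with a long orbit to one with a full orbit is the ``endgame'' of Bourgain, Gamburd and Sarnak \cite{BGS}. We are spared the harder parts of their argument because we are free to choose the primes.

The hypothesis modulo $4$ in (b) is used in the choice of the three shifts and in the construction of the initial point. We do not know how to remove it.

\subsection{Numerical examples}
The pattern $\{0,1,2,8\}$ lies in the exceptional $2$-adic class. The proof of Lemma \ref{lem:one} gives $n=10368$, and indeed
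\begin{align*}
 10368&=72^2+72^2, & 10369&=63^2+80^2,\\
 10370&=31^2+97^2, & 10376&=70^2+74^2.
\end{align*}
For a small illustration of (b), take $(g_1,\dots,g_5)=(0,2,3,1,4)$, $\tau=5$ and $\alpha=1$. (Here three of the four linear forms equal $1$.) Then $(\alpha_1,\alpha_2,\alpha_3)=(1,9^2,11^2)$, and \eqref{eq:surface} reads
\[
 t^2+41=(bc+29)^2+(b+c)^2.
\]
The initial point is $(b,c,t)=(199,0,201)$, where $5\nmid t^2+1$. One move takes it to $(68058,199,13543743)$, where $5\mid t^2+1$. Hence $n=(13543743^2+1)/10$ begins a five-term progression in $\SS$ with difference $4$.

\section{Notation}\label{sec:notation}

The letters $p$, $q$ and $\ell$ denote primes. We write $n+\bh:=\{n+h:h\in\bh\}$. We write $\omega(m)$ for the number of prime divisors of $m$ and $\rad(m)$ for their product, and $\mu$ and $\varphi$ are the functions of M\"obius and Euler. We use without comment that a positive integer lies in $\SS$ if and only if each prime $p\equiv3\bmod4$ divides it to an even power. In particular, an integer that is a quotient of two elements of $\SS$, or a sum of two rational squares, lies in $\SS$.

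Implied constants are absolute in Lemmas \ref{lem:index} and \ref{lem:weil}, where $o(1)$ refers to $\ell\to\infty$. In Section \ref{sec:key} they may depend on $g_1,\dots,g_5$, and $o(1)$ refers to $R\to\infty$.

\section{Proof of Theorem \ref{thm:main} (a)}\label{sec:four}

\begin{lemma}\label{lem:one}
If $\bh\subseteq S_2$ has four elements, then $n+\bh\subseteq\SS$ for some integer $n$.
\end{lemma}

\begin{proof}
If all elements of $\bh$ are even, then $\frac12\bh\subseteq S_2$, and a solution $n$ for $\frac12\bh$ gives the solution $2n$ for $\bh$. We may therefore assume that some element is odd. Note that each element of $S_2$ is congruent to $0$ or $1$ modulo $4$, or else to $2$ modulo $8$.

Call an integer $\gamma$ a \emph{vertex} of the pair $\{h,h'\}$ if $h-\gamma$ and $h'-\gamma$ are both squares. Suppose that $\bh$ splits into two pairs with vertices $\gamma,\gamma'$ satisfying $\gamma-\gamma'\not\equiv2\bmod4$. Then $\gamma-\gamma'=t^2-t'^2$ for some integers $t,t'$, and $n=t^2-\gamma=t'^2-\gamma'$ is a solution.

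With $e:=h'-h$, we have the following vertices:
\begin{align*}
 &h-\big((e-1)/2\big)^2\equiv h\bmod 4&&\text{if }e\equiv1\bmod4,\\
 &h-(e/4-1)^2\equiv h\bmod4&&\text{if }e\equiv4\bmod8,\\
 &h-(e/4-1)^2\equiv h-1\bmod4&&\text{if }8\mid e,\\
 &h-(e/8-2)^2\equiv h\bmod 4&&\text{if }16\mid e.
\end{align*}
Define the type of a pair in $S_2$ to be its pair of residues modulo $4$. The list shows that:
\begin{itemize}
\item a pair of type $(0,1)$ has a vertex $\equiv0\bmod4$;
\item a pair of type $(1,2)$, $(1,1)$ or $(2,2)$ has a vertex $\equiv0$ or $1\bmod4$;
\item a pair of type $(0,0)$ has a vertex $\equiv0$ or $3\bmod4$, and it has one $\equiv0\bmod4$ unless $e\equiv8\bmod16$.
\end{itemize}

If $\bh$ has at least two odd elements, pair each even element with an odd one, and pair any remaining odd elements together. Both pairs then have vertices $\equiv0$ or $1\bmod4$, and we are done. Suppose that $\bh$ has exactly one odd element. If two of the others are $\equiv2\bmod4$, pair those two, and the same conclusion holds. If all three of the others are $\equiv0\bmod4$, we have vertices $\gamma\equiv0$ and $\gamma'\equiv0$ or $3\bmod4$, which again suffices. Otherwise we split $\bh$ into pairs of types $(0,0)$ and $(1,2)$, and we are done unless the first pair has difference $\equiv8\bmod16$.

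Thus it remains to treat the case
\[
 h_1\equiv h_2\equiv0\bmod4,\quad h_2-h_1\equiv8\bmod16,\quad h_3\equiv1\bmod4,\quad h_4\equiv2\bmod8.
\]
Here $8\mid h_1$, since otherwise one of $h_1/4$ and $h_2/4$ would be $\equiv3\bmod4$. Write the odd number $(h_2-h_1)/8$ as $w_2^2-w_1^2$, and put
\[
 \gamma:=h_1-8w_1^2=h_2-8w_2^2,\qquad a:=h_3-\gamma,\qquad a':=(h_4-\gamma)/2.
\]
Then $a\equiv a'\equiv1\bmod4$. Let $m:=1$ if $a'\equiv5\bmod8$, let $m:=2$ if $a'\equiv1\bmod8$, and set
\[
 D:=m^2(2a-1)+4m^4-a'.
\]
We claim that $D=(my)^2-z^2$ for some integers $y,z$ with $y$ odd. If $m=1$ then $8\mid D$, and we take $y=D/4+1$ and $z=D/4-1$. If $m=2$ then $D\equiv3\bmod8$, and we take $y=(D+1)/4$ and $z=(D-1)/2$.

Now $t:=(2a-1-y^2)/4$ is an integer, and $4m^2t=a'-4m^4-z^2$ by the definition of $D$. For $n:=2t^2-\gamma$ we therefore have
\begin{align*}
 n+h_j&=2(t^2+4w_j^2)\qquad(j=1,2),\\
 2(n+h_3)&=4t^2+2a=(2t+1)^2+y^2,\\
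 \tfrac12(n+h_4)&=t^2+a'=(t+2m^2)^2+z^2.
\end{align*}
Hence $n+\bh\subseteq\SS$.
\end{proof}

\begin{lemma}\label{lem:many}
Let $\bh$ be a set of four integers with $n_1+\bh\subseteq\SS$ for some integer $n_1$. Then, for large $x$, there are $\gg_{\bh}\log x$ positive integers $n\le x$ with $n+\bh\subseteq\SS$.
\end{lemma}

\begin{proof}
Write $n_1+h_j=|z_j|^2$ with $z_j\in\ZZ[i]$. At most one $z_j$ vanishes, so we may label the shifts so that $z_1z_2\ne0$. For an integer $\lambda$, to be chosen, put
\[
 \zeta:=\frac{\lambda+i}{\lambda-i},\qquad w:=i(\lambda^2+1)(z_1-\zeta z_2),\qquad w':=i(z_3-z_4).
\]
Then $w$ and $w'$ are Gaussian integers. They are nonzero, because $|\zeta|=1$ and the $|z_j|$ are distinct. Put
\[
 A:=|w|^2,\quad B:=\operatorname{Re}(z_1\bar w),\qquad A':=|w'|^2,\quad B':=\operatorname{Re}(z_3\bar w').
\]
Since $w$ is orthogonal to $z_1-\zeta z_2$, the number $n=n_1+As^2+2Bs$ satisfies
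\[
 n+h_1=|z_1+sw|^2,\qquad n+h_2=|\zeta z_2+sw|^2.
\]
Similarly, $n=n_1+A's'^2+2B's'$ satisfies $n+h_j=|z_j+s'w'|^2$ for $j=3,4$. So every integer solution of
\begin{equation}\label{eq:conic}
 As^2+2Bs=A's'^2+2B's'
\end{equation}
yields an integer $n$ with $n+\bh\subseteq\SS$.

We now choose $\lambda$. We have $B=0$ only if $\zeta z_2/z_1$ is real, which excludes at most two values of $\lambda$. Take a prime $p\equiv1\bmod4$ not dividing $A'|z_1z_2|^2$, and take $\lambda$, different from the excluded values, such that $p$ divides $\lambda^2+1$ exactly once. We have
\[
 A=(\lambda^2+1)\,\big|(\lambda-i)z_1-(\lambda+i)z_2\big|^2.
\]
Each Gaussian prime above $p$ divides exactly one of $\lambda\pm i$, so $p$ does not divide the second factor. Hence $AA'$ is a positive nonsquare, and $B\sqrt{A'}+B'\sqrt A\ne0$.

With $X=As+B$ and $Y=A's'+B'$, equation \eqref{eq:conic} becomes
\begin{equation}\label{eq:pell}
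 A'X^2-AY^2=A'B^2-AB'^2.
\end{equation}
Let $\varepsilon>1$ be the square of a unit of norm one in $\ZZ[\sqrt{AA'}]$, and write $\varepsilon^j=x_j+y_j\sqrt{AA'}$, so that $x_j\equiv1\bmod AA'$. The integers
\[
 X_j:=x_jB+y_jAB',\qquad Y_j:=x_jB'+y_jA'B
\]
satisfy \eqref{eq:pell}, and $X_j\equiv B\bmod A$ and $Y_j\equiv B'\bmod A'$. They therefore give integer solutions of \eqref{eq:conic}. Finally,
\[
 2X_j\sqrt{A'}=\varepsilon^j\big(B\sqrt{A'}+B'\sqrt A\big)+\varepsilon^{-j}\big(B\sqrt{A'}-B'\sqrt A\big).
\]
So the corresponding values $n=n_1+(X_j^2-B^2)/A$ are asymptotic to a positive multiple of $\varepsilon^{2j}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (a)]
If $n_0+\bh\subseteq S_2$, apply Lemma \ref{lem:one} to $n_0+\bh$, and then apply Lemma \ref{lem:many}.

It remains to check that such an $n_0$ exists when $\mathfrak S_{\bh}>0$. In that case $\delta_{\bh}(2)>0$. So for large $\beta$ there are more than $8$ residues $n\bmod2^\beta$ for which all elements of $n+\bh$ are sums of two squares modulo $2^\beta$. For at most $8$ residues is some element of $n+\bh$ divisible by $2^{\beta-1}$. Let $n_0$ represent one of the others. Each $n_0+h$ is then congruent modulo $2^\beta$ to an element of $\SS$ not divisible by $2^{\beta-1}$, so its odd part is $\equiv1\bmod4$.
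\end{proof}

\section{Deducing Theorem \ref{thm:main} (b) from Proposition \ref{prop:key}}\label{sec:deduce}

\begin{lemma}\label{lem:triple}
Among any five distinct integers there are three, $g<g'<g''$, such that $g\equiv g'\bmod2$ and two of $g,g',g''$ are congruent modulo $3$.
\end{lemma}

\begin{proof}
Let the integers be $a_1<\dots<a_5$, and suppose that there is no such triple. In other words, whenever $i<j<l$ and $a_i\equiv a_j\bmod2$, the numbers $a_i,a_j,a_l$ are distinct modulo $3$.

Two of $a_1,a_2,a_3$ have the same parity. Taking these two with $l=4$ and with $l=5$ gives $a_4\equiv a_5\bmod3$. It follows that none of $a_1,a_2,a_3$ has the parity of $a_4$, so all three have the same parity. The triples $(a_1,a_2,a_3)$ and $(a_1,a_2,a_4)$ now give $a_3\equiv a_4\bmod3$, while the triple $(a_1,a_3,a_4)$ gives $a_3\not\equiv a_4\bmod3$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm:main} (b)]
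After a translation, $\bh=\{4g_1,\dots,4g_5\}$. By Lemma \ref{lem:triple} we may label the $g_j$ so that Proposition \ref{prop:key} applies. Let $(b,c,t)$ be one of the solutions it provides. Both $t$ and $\alpha$ are odd, so
\[
 n:=\frac{t^2+\alpha}{2\tau}
\]
is an integer, and $2\tau(n+4g_j)=t^2+\alpha_j$ for every $j$.

We have $t^2+\alpha_j\in\SS$ for $j\le3$ by (i), and for $j=4$ by \eqref{eq:surface}. Since $\alpha_5=\alpha_4+4E$, equation \eqref{eq:surface} also gives
\[
 t^2+\alpha_5=(bc+E+1)^2+(b-c)^2.
\]
As $2\tau\in\SS$, we conclude that $n+\bh\subseteq\SS$. Moreover $n\to\infty$ as $|t|\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AP}]
If $4\mid d$, apply Theorem \ref{thm:main} (b). If $d$ is odd, any four consecutive terms include one that is $\equiv3\bmod4$. If $d\equiv2\bmod4$, then either the terms are odd and one of them is $\equiv3\bmod4$, or they are even and halving them reduces us to the case of odd $d$.
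\end{proof}

\section{Preliminaries}\label{sec:prelims}

We need two external results. The first is a special case of the main theorem of Green and Tao \cite{GT10}, made unconditional by \cite{GT12,GTZ}. It follows from that theorem on substituting $\boldsymbol n=Q\boldsymbol n'+\boldsymbol a$.

\begin{theorem}\label{thm:GT}
Let $\psi_0,\dots,\psi_3$ be pairwise nonproportional binary linear forms with integer coefficients. Let $\cK\subseteq\RR^2$ be a compact convex set, with nonempty interior, on which they are all positive. Let $Q\ge1$ and $\boldsymbol a\in\ZZ^2$. Suppose that for each prime $p$ there is some $\boldsymbol n\equiv\boldsymbol a\bmod Q$ with $p\nmid\psi_0(\boldsymbol n)\cdots\psi_3(\boldsymbol n)$. Then, for large $R$, there are $\gg R^2/(\log R)^4$ points $\boldsymbol n\in R\cK\cap\ZZ^2$ with $\boldsymbol n\equiv\boldsymbol a\bmod Q$ at which all four forms are prime.
\end{theorem}

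The second is Weil's bound: a smooth, projective, geometrically irreducible curve of genus $g$ over $\FF_\ell$ has $\ell+1+\vartheta$ rational points, where $|\vartheta|\le2g\sqrt\ell$. For this, and for Kummer theory and the Hurwitz formula, see \cite{Sti}.

For the rest of this section, let $\ell\equiv1\bmod4$ be a prime, and fix $\iota\in\FF_\ell$ with $\iota^2=-1$. Call $u\in\FF_\ell$ \emph{regular} if $u^2\notin\{-3,0,1,5,9\}$. For regular $u$ put
\begin{equation}\label{eq:vb}
 v:=\frac{5-u^2}{4},\qquad b_0:=-\frac{3+u^2}{4}.
\end{equation}
Then
\[
 b_0^2=u^2+v^2-1,\qquad uvb_0(u^2-1)(v^2-1)\ne0.
\]
Let $C$ be the affine conic
\[
 C:\quad b^2-2vbc+c^2=b_0^2.
\]
Fix a root $\epsilon\in\overline{\FF}_\ell$ of $T^2-2vT+1$. The function
\[
 \xi:=(b-\epsilon^{-1}c)/b_0
\]
has reciprocal $(b-\epsilon c)/b_0$, and it is an isomorphism $C\to\GG_m$ over $\overline{\FF}_\ell$. It makes $C$ an algebraic group defined over $\FF_\ell$, with identity $(b_0,0)$. It identifies $C(\FF_\ell)$ with $\FF_\ell^\times$ if $\epsilon\in\FF_\ell$, and with the norm-one subgroup of $\FF_{\ell^2}^\times$ otherwise. Thus $C(\FF_\ell)$ is cyclic of order $\ell\mp1$.

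The map $(b,c)\mapsto(2vb-c,b)$ multiplies $\xi$ by $\epsilon$. We write $\ind_\ell(u)$ for the index in $C(\FF_\ell)$ of the subgroup generated by $\epsilon$. It depends only on $u^2$.

\begin{lemma}\label{lem:index}
For $z\ge1$, at most $\ell^{1+o(1)}/z$ regular $u\in\FF_\ell$ satisfy $\ind_\ell(u)>z$.
\end{lemma}

\begin{proof}
The element $\epsilon$ determines $v$, and hence $u^2$. In a cyclic group of order $\ell\mp1$, each subgroup of index greater than $z$ has at most $(\ell+1)/z$ elements, and there are $\ell^{o(1)}$ subgroups.
\end{proof}

Next, let $X^\circ$ be the curve of triples $(b,c,y)$ with
\[
 (b,c)\in C,\qquad y^2=1+c^2,\qquad y^2\ne u^2.
\]
On it define
\begin{equation}\label{eq:functions}
 t:=bc+v,\qquad \eta:=y+c,\qquad \rho:=\frac{t+by}{\iota(y+u)}.
\end{equation}
We have
\begin{equation}\label{eq:norms}
 \eta\,(y-c)=1,\qquad (t+by)(t-by)=y^2-u^2,
\end{equation}
so $\eta$ and $\rho$ have no zeros or poles on $X^\circ$.

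\begin{lemma}\label{lem:weil}
Let $\ell$ be sufficiently large and let $u$ be regular. Let $d$ divide $\#C(\FF_\ell)$, and write $\ell-1=fm$ with $m$ odd. Suppose that $df\le\ell^{2/5}$. Then there is a point $(b,c,y)\in X^\circ(\FF_\ell)$ such that
\begin{itemize}
\item[(i)] $(b,c)$ is a $d$th power in $C(\FF_\ell)$;
\item[(ii)] $\rho$ is an $f$th power in $\FF_\ell^\times$;
\item[(iii)] for no prime $q\mid m$ is $\eta$ a $q$th power in $\FF_\ell^\times$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with the geometry, working over $\overline{\FF}_\ell$. As a function of $\xi$,
\[
 c=b_0\,\frac{\xi-\xi^{-1}}{\epsilon-\epsilon^{-1}},
\]
so $c$ has degree two, with simple poles at $\xi=0$ and $\xi=\infty$. As a quadratic in $b$, the equation of $C$ has discriminant $4\big((v^2-1)c^2+b_0^2\big)$. This equals $4u^2$ when $c^2=-1$, and $4u^2v^2$ when $c^2=u^2-1$. Hence $c$ is unramified above all of these values.

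In particular $1+c^2$ has four simple zeros on $C$. So $X^\circ$ is smooth and geometrically irreducible, and its smooth completion $X$ has genus one. The complement $X\setminus X^\circ$ consists of four points at infinity and eight points with $y^2=u^2$.

We need three particular points of $X$. Above $\xi=0$ there are two points $Q_\pm$, at which $y/c=\mp1$. By \eqref{eq:norms},
\begin{equation}\label{eq:Q}
 \ord_{Q_\pm}\xi=1,\qquad \ord_{Q_\pm}\eta=\pm1.
\end{equation}
Next, choose $c_1$ with $c_1^2=u^2-1$, and let $P$ be the point
\[
 b=v(c_1-u),\qquad c=c_1,\qquad y=u.
\]
At $P$ we have $b\ne0$ and $t=-ub$, so that $t+by=0$, while $t-by\ne0$ and $y+u\ne0$. Also $c-c_1$ is a local parameter at $P$, because $c$ is unramified there and $y\ne0$. Since $c_1\neq0$, the function $y^2-u^2=c^2-c_1^2$ has a simple zero at $P$. By \eqref{eq:norms},
\begin{equation}\label{eq:P}
 \ord_P\rho=1,\qquad \ord_P\xi=\ord_P\eta=0.
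\end{equation}

Now let $e\mid m$. Let $Y_e\to X^\circ$ be the pullback, under the morphism
\[
 \big((b,c),\eta,\rho\big):X^\circ\to C\times\GG_m\times\GG_m,
\]
of the isogeny that raises the three coordinates to the powers $d$, $e$ and $f$. It is an \'etale cover of degree $def$, defined over $\FF_\ell$, and its degree is prime to $\ell$.

We claim that $Y_e$ is geometrically irreducible. By Kummer theory it suffices to show that, for integers $a_1,a_2,a_3$, the product $\xi^{a_1/d}\eta^{a_2/e}\rho^{a_3/f}$ can lie in $\overline{\FF}_\ell(X)$ only if all three exponents are integers. Taking its order at $P$ shows that $a_3/f\in\ZZ$. Taking its orders at $Q_\pm$ then shows that $a_1/d\pm a_2/e\in\ZZ$. Thus $2a_2/e\in\ZZ$. As $e$ is odd, we get $a_2/e\in\ZZ$, and then $a_1/d\in\ZZ$. This proves the claim.

The cover is tame and is branched above at most twelve points of $X$. By the Hurwitz formula, the completion of $Y_e$ has genus $O(def)$, and it has $O(def)$ points outside $Y_e$. Weil's bound gives
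\[
 \#Y_e(\FF_\ell)=\ell+O\big(def\sqrt\ell\big).
\]
Let $N_e$ be the number of points of $X^\circ(\FF_\ell)$ that satisfy (i) and (ii) and at which $\eta$ is an $e$th power. The kernel of the isogeny consists of $\FF_\ell$-rational points. So each of these $N_e$ points has $def$ preimages in $Y_e(\FF_\ell)$, and the other points of $X^\circ(\FF_\ell)$ have none. Therefore $N_e=\ell/(def)+O(\sqrt\ell)$.

By inclusion--exclusion, the number of points satisfying (i), (ii) and (iii) is
\[
 \sum_{e\mid m}\mu(e)N_e=\frac{\ell}{df}\cdot\frac{\varphi(m)}{m}+O\big(2^{\omega(m)}\sqrt\ell\big).
\]
The main term is at least $\ell^{3/5-o(1)}$ and the error term is at most $\ell^{1/2+o(1)}$. So the count is positive for large $\ell$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

For integers $r,s$ put $r_j:=r-2g_js$ for $j=1,2,3$, and define
\begin{gather*}
 \tau:=-s\,r_1r_2r_3,\\
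 u_1:=r_1r_2+r_1r_3-r_2r_3,\quad u_2:=r_1r_2+r_2r_3-r_1r_3,\quad u_3:=r_1r_3+r_2r_3-r_1r_2.
\end{gather*}
Then $u_2+u_1=2r_1r_2$ and $u_2-u_1=2r_3(r_2-r_1)=-4(g_2-g_1)sr_3$. Hence $u_2^2-u_1^2=8\tau(g_2-g_1)$, and likewise $u_3^2-u_1^2=8\tau(g_3-g_1)$. So with $\alpha:=u_1^2-8\tau g_1$ we have
\begin{equation}\label{eq:squares}
 \alpha_j=\alpha+8\tau g_j=u_j^2\qquad(j=1,2,3).
\end{equation}

Let $\varsigma:=1$ if $g_3\not\equiv g_1\bmod2$, and $\varsigma:=-1$ otherwise. Consider the linear forms
\[
 \ell_0:=s,\qquad \ell_1:=\varsigma r_1,\qquad \ell_2:=\varsigma r_2,\qquad \ell_3:=-r_3,
\]
whose product is $\tau$. They are all positive on an open sector of the half-plane $s>0$. This sector is $2g_2<r/s<2g_3$ if $\varsigma=1$, and $r/s<2g_1$ if $\varsigma=-1$. Fix a closed disc $\cK$ inside it.

We restrict $(r,s)$ to the class modulo $4$ given by $s\equiv1$ and $r_3\equiv3\bmod4$. Since $g_1\equiv g_2\bmod2$, we then have $r_1\equiv r_2\equiv\varsigma\bmod4$. Hence
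\[
 \ell_0\equiv\ell_1\equiv\ell_2\equiv\ell_3\equiv1\bmod4.
\]
In particular the $u_j$ are odd, so \eqref{eq:squares} gives part (i) of the proposition.

\begin{lemma}\label{lem:primes}
For every large $R$ there is a point $(r,s)\in R\cK\cap\ZZ^2$, in the above class modulo $4$, such that $\ell_0,\dots,\ell_3$ are distinct primes and the following hold for each $i$.
\begin{itemize}
\item[(i)] The residue of $u_1$ modulo $\ell_i$ is regular, and $\ind_{\ell_i}(u_1)\le R^{1/10}$.
\item[(ii)] Let $M_i:=\prod_{j\ne i}(\ell_j^2-1)$, and let $F_i$ be the largest divisor of $\ell_i^2-1$ all of whose prime factors divide $M_i$. Then $F_i\le R^{1/10}$.
\end{itemize}
\end{lemma}

\begin{proof}
No prime divides $\tau$ for every $(r,s)$ in our class. Indeed $\tau$ is odd, and modulo an odd prime $p$ we may take $s\equiv1$ and $r\not\equiv2g_1,2g_2,2g_3$. For $p=3$ this is possible because two of $g_1,g_2,g_3$ are congruent modulo $3$. By Theorem \ref{thm:GT}, there are $\gg R^2/(\log R)^4$ points at which all the $\ell_i$ are prime. At each of them $\ell_i\asymp R$. We show that only $R^{2-1/240+o(1)}$ of these points violate (i) or (ii). Note that (ii) forces the $\ell_i$ to be distinct.

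For (i), fix $i$ and the value of $\ell_i$, for which there are $O(R)$ choices. If $i=0$, the point is determined by $r$, and $u_1^2\equiv r^4\bmod\ell_0$. If $i=1$, the point is determined by $s$, and
\[
 u_1^2\equiv(r_2r_3)^2\equiv16(g_1-g_2)^2(g_1-g_3)^2s^4\bmod\ell_1.
\]
The cases $i=2,3$ are similar, since $u_1^2\equiv u_i^2\bmod\ell_i$. In each case the free variable ranges over an interval of length $O(\ell_i)$, and for large $R$ the coefficient is nonzero modulo $\ell_i$. So each value of $u_1^2\bmod\ell_i$ comes from $O(1)$ points. By Lemma \ref{lem:index}, condition (i) fails for at most $R^{2-1/10+o(1)}$ points in all.

Suppose that (ii) fails for some $i$. There are twelve choices of an index $j\ne i$ and two signs. For one of them, the number $a=\ell_i\pm1$ has a divisor $F>R^{1/120}$ such that $\rad(F)$ divides $a'=\ell_j\pm1$. Given $a'\ll R$, the number of such $a\ll R$ is
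\[
 \ll R\sum_{\substack{F>R^{1/120}\\ \rad(F)\mid a'}}\frac1F
 \le R^{1-1/240}\prod_{p\mid a'}\big(1-p^{-1/2}\big)^{-1}
 \le R^{1-1/240}\,4^{\omega(a')}=R^{1-1/240+o(1)}.
\]
Since $\ell_i$ and $\ell_j$ determine $(r,s)$, condition (ii) fails for at most $R^{2-1/240+o(1)}$ points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix a large $R$ and a point $(r,s)$ as in Lemma \ref{lem:primes}. It remains to prove part (ii) of the proposition.

In terms of the variable $v:=t-bc-E$, equation \eqref{eq:surface} becomes
\begin{equation}\label{eq:markoff}
 b^2+c^2-2vbc=v^2+2E(v+1)+\alpha_4-1.
\end{equation}
This surface is preserved by the maps
\begin{align*}
 \Phi(b,c,v)&:=(2vb-c,\ b,\ v),\\
 \sigma_1(b,c,v)&:=(2vc-b,\ c,\ v),\\
 \sigma_2(b,c,v)&:=(b,\ c,\ -v-2bc-2E).
\end{align*}
The last of these simply changes the sign of $t$. All three preserve the set of integer points with $v$ odd and $bc$ even. Since $E$ is even, $t$ is odd at every such point.

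We have $\alpha_4\equiv u_1^2\equiv1\bmod8$, so $\Delta:=(E-1)^2-\alpha_4$ is divisible by $8$. Thus
\[
 b=b_0:=\Delta/4-1,\qquad c=0,\qquad t=\Delta/4+1
\]
is a solution of \eqref{eq:surface}. Call it $P_0$. At $P_0$, both $b_0$ and $v_0:=\Delta/4+1-E$ are odd.

Modulo $\ell_i$ we have $E\equiv0$ and $\alpha_4\equiv\alpha\equiv u^2$, where $u$ is the residue of $u_1$. So $\Delta\equiv1-u^2$, and $v_0$ and $b_0$ reduce to the quantities in \eqref{eq:vb}. The curve $v=v_0$ on \eqref{eq:markoff} reduces to the conic $C=C_i$ of Section \ref{sec:prelims}. The point $P_0$ reduces to the identity of $C_i$, and $\Phi$ acts on $C_i$ as multiplication by $\epsilon=\epsilon_i$.

\smallskip
\emph{The first move.} Let $d_i$ be the index in $C_i(\FF_{\ell_i})$ of the subgroup generated by $\epsilon_i^{M_i}$. The order of $\epsilon_i$ divides $\ell_i^2-1$, so its greatest common divisor with $M_i$ is at most $F_i$. Hence $d_i\le F_i\ind_{\ell_i}(u_1)\le R^{1/5}$.

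Write $\ell_i-1=f_im_i$, where $f_i$ is the largest divisor of $\ell_i-1$ all of whose prime factors divide $M_i$. Then $4\mid f_i$ and $f_i\le F_i\le R^{1/10}$. Also $m_i$ is coprime to $f_i$, and to $\ell_j-1$ for every $j\ne i$. In particular $m_i$ is odd.

Since $d_if_i\le R^{3/10}\le\ell_i^{2/5}$, Lemma \ref{lem:weil} applies with $d=d_i$, $f=f_i$ and $m=m_i$. Let $y_i$, $\eta_i$ and $\rho_i$ be the values of $y$, $\eta$ and $\rho$ at the point it provides. The image of that point in $C_i(\FF_{\ell_i})$ is a $d_i$th power, so it equals $\epsilon_i^{M_i\nu_i}$ for some integer $\nu_i\ge0$. For an integer $J\ge0$ put
\[
 \nu:=\sum_{i=0}^3M_i\nu_i+J\prod_{i=0}^3(\ell_i^2-1),\qquad P_1:=\Phi^\nu(P_0).
\]
For $j\ne i$ the order of $\epsilon_i$ divides $M_j$. Therefore $P_1$ reduces modulo $\ell_i$ to the chosen point of $C_i$, for each $i$.

\smallskip
\emph{The second move.} Let $\Psi:=\sigma_1\circ\sigma_2$. This map fixes $c$, so $y_i^2=1+c^2$ in $\FF_{\ell_i}$ at every point $\Psi^j(P_1)$. Modulo $\ell_i$, equation \eqref{eq:surface} reads $t^2+u^2=(1+b^2)(1+c^2)$. Putting $\theta_i:=t+by_i$ and $\theta_i':=t-by_i$, we thus have
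\begin{equation}\label{eq:theta}
 \theta_i\theta_i'=y_i^2-u^2\ne0
\end{equation}
at all of these points. Modulo $\ell_i$ the map $\sigma_1$ is given by
\[
 (b,t)\longmapsto\big(2ct-(2c^2+1)b,\ (2c^2+1)t-2c(c^2+1)b\big).
\]
Since $\eta_i^2=2c^2+1+2cy_i$, it replaces $\theta_i$ by $\eta_i^2\theta_i'$. The map $\sigma_2$ replaces $\theta_i'$ by $-\theta_i$. Hence $\Psi$ multiplies $\theta_i$ by $-\eta_i^2$.

Let $K:=f_0f_1f_2f_3$. It is a multiple of $4$ and of $f_i$, and it is coprime to $m_i$. By Lemma \ref{lem:weil} (iii), the element $\eta_i^K$ generates the subgroup of order $m_i$ in $\FF_{\ell_i}^\times$. By Lemma \ref{lem:weil} (ii), this subgroup contains $\rho_i$. The $m_i$ are pairwise coprime, so by the Chinese remainder theorem there is an integer $\kappa\ge0$ such that
\[
 \eta_i^{K\kappa}\rho_i=1\quad\text{in }\FF_{\ell_i}\qquad(i=0,1,2,3).
\]
Put $P_2:=\Psi^{K\kappa/2}(P_1)$, and note that the exponent is even.

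At $P_1$ we have $\theta_i=\iota(y_i+u)\rho_i$, by \eqref{eq:functions}. So at $P_2$ we have $\theta_i=\iota(y_i+u)$, and then $\theta_i'=-\iota(y_i-u)$ by \eqref{eq:theta}. Adding these gives $t=\iota u$ in $\FF_{\ell_i}$. Therefore $\ell_i\mid t^2+\alpha$ for each $i$. In other words, $\tau\mid t^2+\alpha$ at $P_2$. We have already seen that $t$ is odd there.

\smallskip
\emph{The size of $t$.} The $c$-coordinate of $P_2$ equals that of $P_1$. This is the term $x_\nu$ of the sequence defined by
\[
 x_0=0,\qquad x_1=b_0,\qquad x_{j+1}=2v_0x_j-x_{j-1}.
\]
Here $b_0\ne0$. Also $|v_0|\ge3$, because $v_0$ is odd and $v_0\not\equiv\pm1\bmod\ell_0$. So $|x_j|$ is strictly increasing, and $|c|\to\infty$ as $J\to\infty$. When $|c|>|E|+1$, the right-hand side of \eqref{eq:surface} is at least $(|c|-|E|-1)^2$, as one sees by treating the cases $b=0$ and $b\ne0$ separately. Hence $|t|\to\infty$ as $J\to\infty$, and the proof is complete.
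\end{proof}

\end{document}
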